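# The transition at λ = √2 π in the four-dimensional Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $1-\Delta-\lambda|\log\varepsilon|^{-1/2}\xi_\varepsilon$ on the four-dimensional torus, where $\xi_\varepsilon$ is mollified white noise. We prove a central limit theorem for the renormalised Green's function for every $\lambda<\sqrt2\,\pi$. It was previously known only for sufficiently small $\lambda$. For every $\lambda\ge\sqrt2\,\pi$ we prove that the theorem fails, whatever the renormalisation. We also find a second transition, at $\lambda=2\pi/\sqrt3$, beyond which the bottom of the spectrum tends to $-\infty$ although the central limit theorem still holds.

## 1. Introduction

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^4$ and let $\xi$ be white noise on $\mathbb T$. Let $\rho\ge0$ be smooth and compactly supported with integral one. Put $\rho_\varepsilon=\varepsilon^{-4}\rho(\cdot/\varepsilon)$, $\xi_\varepsilon=\rho_\varepsilon*\xi$, and
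$$H_\varepsilon=1-\Delta-\lambda_\varepsilon\xi_\varepsilon+\nu_\varepsilon,\qquad \lambda_\varepsilon=\frac{\lambda}{\sqrt{|\log\varepsilon|}},\qquad G=(1-\Delta)^{-1},$$
where $\nu_\varepsilon$ is a deterministic constant. The operator $H_\varepsilon$ is almost surely invertible, because the spatial mean of $\xi$ shifts its discrete spectrum by an independent Gaussian variable.

### Previous results

Figari, Orlandi and Papanicolaou [FOP] and Bal [B] proved central limit theorems for elliptic equations with rapidly oscillating random potentials in dimensions $d\le3$. Bal [B, §2.4] identified two limits of that theory: dimension four, where the Green's function ceases to be square integrable, and potentials as strong as white noise. White-noise potentials were later treated for $d\le3$ by renormalisation [AC, La]. In dimension four the problem is scaling-critical, and those methods do not apply.

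The best known results for $H_\varepsilon$ are the following.

* Gabriel and Rosati [GR] proved that each term of the renormalised perturbation series has a Gaussian limit. The limiting covariances sum to a multiple of $(1-\lambda^2/2\pi^2)^{-1}$, and they predicted a phase transition at $\lambda=\sqrt2\,\pi$.
* Deng and Shen [DS] proved the central limit theorem for $H_\varepsilon^{-1}$ itself when $\lambda$ is sufficiently small. They left open whether it holds for all $\lambda<\sqrt2\,\pi$, and whether there is a threshold at all.

### New results

**Theorem 1.** *Let $0<\lambda<\sqrt2\,\pi$, and put*
$$\sigma=(1-\lambda^2/2\pi^2)^{-1/2},\qquad Z=(1-\lambda^2/2\pi^2)^{-1/4}.$$
*There are constants $\nu_\varepsilon=O(\varepsilon^{-2}/|\log\varepsilon|)$ such that the following hold as $\varepsilon\to0$.*

*(a) In law in $H^{-s}(\mathbb T\times\mathbb T)$, for $s$ large enough,*
$$\lambda_\varepsilon^{-1}(H_\varepsilon^{-1}-G)(x,y)\ \longrightarrow\ \sigma\int_{\mathbb T}G(x-u)G(u-y)\,\xi(du).$$

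*(b) For $z\notin\mathbb R$ and $f,f'\in L^2$, $\ \langle f,(H_\varepsilon-z)^{-1}f'\rangle\to\langle f,(1-\Delta-Zz)^{-1}f'\rangle$ in probability.*

**Theorem 2.** *Let $\lambda\ge\sqrt2\,\pi$, and let $\nu_\varepsilon$ be arbitrary real constants.*

*(a) For $z\notin\mathbb R$ and $f,f'\in L^2$, $\ \langle f,(H_\varepsilon-z)^{-1}f'\rangle\to0$ in probability.*

*(b) For any real constants $a_\varepsilon$ bounded away from zero, $\ \lambda_\varepsilon^{-1}|\langle1,H_\varepsilon^{-1}1\rangle-a_\varepsilon|\to\infty$ in probability.*

Thus $\lambda_\varepsilon^{-1}(H_\varepsilon^{-1}-G)$ can be made tight **if and only if** $\lambda<\sqrt2\,\pi$. The fraction of the spectral measure of $f$ that remains at finite energy is $(1-\lambda^2/2\pi^2)_+^{1/4}$.

**Theorem 3.** *Let $\nu_\varepsilon$ be as in Theorem 1.*

*(a) If $\lambda<2\pi/\sqrt3$, then for each $k$ the $k$-th eigenvalue of $H_\varepsilon$ converges in probability to the $k$-th eigenvalue of $Z^{-1}(1-\Delta)$.*

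*(b) If $2\pi/\sqrt3<\lambda<\sqrt2\,\pi$ and $0<a<4-16\pi^2/(3\lambda^2)$, there is $c>0$ such that, with probability tending to one, $H_\varepsilon$ has at least $\varepsilon^{-a}$ eigenvalues below $-c\varepsilon^{-2}$.*

We do not identify the law of the larger fluctuations in Theorem 2(b). In particular, the existence of a non-Gaussian limit in a critical window around $\sqrt2\,\pi$ remains open.

### Method

We eliminate one length scale at a time by Schur complements, and switch the elimination off wherever it is close to singular. The variance of the effective potential follows a one-loop flow with coefficient $1/2\pi^2$. The probability of switching off is governed by the sharp Sobolev inequality [T],
$$S\|u\|_{L^4(\mathbb R^4)}^2\le\|\nabla u\|_2^2,\qquad S^2=32\pi^2/3. \tag{1.1}$$
For $\lambda<\sqrt2\,\pi$, the exceptional set $\Sigma$ at scale $\ell$ therefore has volume much smaller than $\ell^{S^2/4\pi^2}=\ell^{8/3}$. Spectral averaging bounds its effect on the Green's function by $\ell^{-4}|\Sigma|^{3/2}$, so the exponent $8/3$ is exactly what is needed.

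Several ingredients come from elsewhere. Renormalisation group flows for subcritical stochastic PDEs appear in [Ku, Du]. The finite-range decomposition is that of [Bau], and weak-$L^1$ spectral averaging comes from localisation theory [AM]. The role of Sobolev-type variational problems in band tails is known in physics [Ca, BP], and (1.1) governs the large deviations in [Cs]. We use no result of [GR] or [DS].

## 2. A flow with a cutoff

### 2.1 Scales

Write $g=1/|\log\varepsilon|$, $V=\lambda_\varepsilon\xi_\varepsilon-\nu$ and $H=G^{-1}-V$. Fix $\lambda>0$, $0<\gamma\le\min(1,\lambda^{-2})$ and $0<\delta\le\gamma\lambda^2/100$. Put
$$L=100/\delta,\qquad \ell_j=L^j\varepsilon,\qquad \frac1{\hat g_j}=\frac1{\lambda^2g}-\frac{j\log L}{2\pi^2}.$$
The last scale $J$ is always chosen so that
$$\ell_J\le1/\log(1/g),\qquad 0<\hat g_J\le g/\gamma. \tag{2.1}$$
In particular $J\le1/g$. Constants may depend on $\rho,\lambda,\gamma,\delta$. They never depend on $\varepsilon$, $\nu$ or the scale, and $\varepsilon$ is always small.

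Choose a real even Schwartz function $q$ with $\operatorname{supp}\hat q\subset[-\frac12,\frac12]$, $q(0)=0$ and $\int_0^\infty q(t)^2t\,dt=1$. By finite propagation speed, $q_t=q(t\sqrt{1-\Delta})$ has range $t/2$. Let $I_0=(0,\ell_1)$, and $I_j=(\ell_j,\ell_{j+1})$ for $j\ge1$. Define
$$Q_j:L^2(\mathbb T\times I_j,\,dx\,t\,dt)\to L^2(\mathbb T),\qquad Q_jF=\int_{I_j}q_tF(\cdot,t)\,t\,dt,\qquad \Gamma_j=Q_jQ_j^* .$$
Put $\Phi(u)=\int_u^\infty q(t)^2t\,dt$, $\Phi_J=\Phi(\ell_J\sqrt{1-\Delta})$ for $J\ge1$, and $\Phi_0=1$. Then
$$G=\sum_{j<J}\Gamma_j+G_{\ge J},\qquad G_{\ge J}=\Phi_JG .$$
We have $\|Q_j\|\lesssim\ell_j$, and $\Gamma_j$ has range $\ell_{j+1}$. For $j\ge1$ its kernel satisfies $|\nabla^n\Gamma_j|\lesssim\ell_j^{-2-n}$. Since $q(t)=O(t^2)$,
$$\Gamma_je^{ip\cdot x}=O(\ell_j^6)\,e^{ip\cdot x}\quad\text{for bounded }p. \tag{2.2}$$

### 2.2 Norms

Let $\omega_j(x,y)=\exp(-\sqrt{d(x,y)/\ell_j})$. For $j\ge1$, let $\mathcal H_j(x)$ be $H_0^8(B(x,\ell_j))$ with the norm $\|\varphi(x+\ell_j\,\cdot)\|_{H^8}$. For an operator $K:C^\infty\to\mathcal D'$, let $|K|_j(x,y)$ be $\ell_j^{-2}$ times the Hilbert–Schmidt norm of the form $\langle\varphi,K\psi\rangle$ on $\mathcal H_j(x)\times\mathcal H_j(y)$. Set
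$$|K|_j(x)=\sup_y\frac{|K|_j(x,y)}{\omega_j(x,y)},\qquad |K|_{j,1}=\ell_j^{-4}\int|K|_j(x)\,dx .$$
At scale $0$ only multiplication operators occur, and we put $|K|_0(x)=\varepsilon^2\sup_{B(x,\varepsilon)}|K|$. We also use two maximal functions:
$$[K]_j^*(x)=\sup_y\omega_j(x,y)^{1/100}|K|_j(y),\qquad [K]_j(x)=\sup_y\omega_j(x,y)^{1/100}\big(1\wedge|K|_j(y)\big).$$

Let $m\le j$, and let $\theta_z$ be the translates of a smooth bump in $B(0,\ell_m)$ with $\ell_m^{-4}\int\theta_z\,dz=1$. By Sobolev embedding, multiplication by $\theta_z$ maps $\mathcal H_j(x)$ boundedly into the test space at scale $m$. Subtracting first the Taylor polynomial of degree $n\le2$ at $z$ gains a factor $(\ell_m/\ell_j)^{n+1}$. Inserting this partition of unity on both sides of $K$ gives
$$|K|_j(x)\lesssim L^{2(j-m)}\,\ell_j^{-4}\!\int_{B(x,2\ell_j)}|K|_m,\qquad \sup|K|_j\lesssim|K|_{j,1}\lesssim L^{-2(j-m)}|K|_{m,1}. \tag{2.3}$$

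A discrete partition of unity similarly bounds $|K|_j(x)$ by its values at boundedly many nearby points of a fixed $\ell_j/10$-net. Thus suprema can be handled by union bounds. For stationary $K$, the maximal functions obey the same moment bounds as $|K|_j$ and $1\wedge|K|_j$, respectively.

Restriction to the diagonal maps $H^8\otimes H^8$ boundedly into $H^8$. Hence, for a function $U$ and $j\ge1$, $|U|_j(x)$ is bounded by a local $H^{-8}$ norm of $\ell_j^2U(x+\ell_j\,\cdot)$. In particular,
$$|U|_j(x)\lesssim\ell_j^{-2}\int_{B(x,\ell_j)}|U|\lesssim\|U\|_{L^2(B(x,\ell_j))}. \tag{2.4}$$

### 2.3 One step

For real symmetric $K$, put $A=Q_j^*KQ_j$ and
$$b_j(x)=\max\Big\{\|1_{B}A1_{B}\|,\ \frac1{C_1S}\sup_B|K|_j\Big\},\qquad B=B(x,R_0\ell_j).$$
Here $C_1$ is the constant in (3.2) below, which does not involve the cutoff, and $R_0\ge10L$ is large. Let $\chi(x)$ equal $1$ if $b_j(x)\le1-3\delta$ and $0$ if $b_j(x)\ge1-2\delta$, and let it be affine in $b_j(x)$ in between. Define
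$$\Gamma_j^\chi=Q_j\chi^2Q_j^*,\qquad \mathcal N_j(K)=KQ_j\chi(1-\chi A\chi)^{-1}\chi Q_j^*K .$$
The flow is
$$K_0=V,\qquad K_{j+1}=K_j+N_j,\qquad N_j=\mathcal N_j(K_j).$$
It satisfies
$$K_{j+1}=K_j+K_j\Gamma_j^\chi K_{j+1}. \tag{2.5}$$

For a function $u$, put $\|u\|_{j;x}=\max_{n\le8}\ell_j^n\sup_{B(x,\ell_j)}|\nabla^nu|$ if $j\ge1$, and $\|u\|_{0;x}=\varepsilon^{-2}\|u\|_{L^2(B(x,\varepsilon))}$.

**Lemma 4.** *If $R_0$ is large enough, the following hold for all $K,K'$.*

*(a) $\|\chi A\chi\|\le1-\delta$. Hence $0\le\mathcal N_j(K)\le\delta^{-1}K\Gamma_j^\chi K$.*

*(b) $|\mathcal N_j(K)|_{j+1}(x,y)\lesssim\omega_{j+1}(x,y)^2$, and*
$$|\mathcal N_j(K)-\mathcal N_j(K')|_{j+1}\lesssim([K]_j+[K']_j)\,[K-K']_j .$$

*(c) $|K\Gamma_jK'|_{j+1}\lesssim[K]_j^*[K']_j^*$, and likewise for three factors. The remainder $\mathcal R(K)=\mathcal N_j(K)-K\Gamma_jK-K\Gamma_jK\Gamma_jK$ satisfies*
$$|\mathcal R(K)-\mathcal R(K')|_{j+1}\lesssim([K]_j^*+[K']_j^*)^3\,[K-K']_j^* .$$

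*(d) $\|\Gamma_j^\chi(K+\mathcal N_j(K))u\|_{j;x}\lesssim[K]_j(x)\,\sup_y\omega_j(x,y)^{1/100}\|u\|_{j+1;y}$.*

*Proof.* Rescale so that $\ell_j=1$, and split operators into blocks indexed by unit cubes. The $(y,z)$ blocks of $A$ and $Q_j^*K$ are bounded by $C\omega_j(y,z)$ times the supremum of $|K|_j$ near $y$. For $Q_j^*K$ this is a Hilbert–Schmidt bound on the test space. When $j=0$, use the test spaces $\mathcal H_1$, whose embedding into $L^2$ is Hilbert–Schmidt. Near the support of $\chi$ we have $|K|_j\le C_1S$. So $T=\chi A\chi$ has blocks $O(\omega_j)$, uniformly in $K$ and $R_0$.

Take translates $\phi_z$ of a bump of radius $R_0/2$ with $\int\phi_z^2dz=1$. By the definition of $\chi$, $\|\int\phi_zT\phi_z\,dz\|\le1-2\delta$. This operator is an average of $e^{ip\cdot x}Te^{-ip\cdot x}$ over frequencies of mean size $O(1/R_0)$. By Schur's test it differs from $T$ by $O(1/R_0)$. This proves (a).

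Conjugate $T$ by $e^F$, where $F=\min(\mu d,\frac12\sqrt d)$ and $d$ is the distance to a fixed point. By subadditivity of $F$ and Schur's test, this changes $T$ by less than $\delta/2$ if $\mu$ is a small constant. Hence $(1-T)^{-1}$ has blocks $O(\omega_j^{1/2})$.

Every expression in (b)–(d) is now a sum over chains of boundedly many blocks. A block of $\chi Q_j^*K$ or of $T$ carries a factor $1\wedge\sup|K|_j$, the supremum being local. Replacing $K$ by $K'$ changes it by at most $C\omega_j\,(1\wedge\sup|K-K'|_j)$. Indeed, if this supremum exceeds one, bound the two blocks separately. Otherwise both operators are bounded wherever either cutoff is nonzero, and $\chi$ is Lipschitz in $K$. Differences of inverses are handled by the resolvent identity.

Moving a local supremum to the point $x$ costs at most $\omega_j^{-1/100}$ on each link. The chains therefore sum to the stated products of maximal functions times $\omega_j(x,y)^{1/4}\le\omega_{j+1}(x,y)^2$. In the difference bound of (b), at least one outer factor is not differenced, and it supplies $[K]_j+[K']_j$.

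For the last bound of (c), expand $(1-T)^{-1}=1+T+T(1-T)^{-1}T$. Each term of $\mathcal R$ then contains four factors $K$, or at least two factors $K$ and a factor $1-\chi^2$. The latter is Lipschitz in $K$ and vanishes when $K$ is locally small. ∎

Summing (b) over scales gives a deterministic off-diagonal bound. For any set $I$ of indices below $j$,
$$\Big|\sum_{m\in I}N_m\Big|_j(x,y)\lesssim\omega_j(x,y)^2\qquad\text{if }d(x,y)\ge10\ell_j. \tag{2.6}$$

## 3. The flow of an $L^2$ potential

An *$(s,s')$-seed at scale $i$* is an operator $U+P$ such that:

* $U$ is a real function supported in a ball of radius one, with $\|U\|_2\le s$;
* $P\ge0$ and $|P|_{i,1}\le s'$;
* if $i=0$, then $P=0$ and $U=\rho_\varepsilon*U'$ with $\|U'\|_2\le s$.

Let $\tilde K_m$, $m\ge i$, be the flow started from $\tilde K_i=U+P$.

**Lemma 5.** *(a) The number of $m$ with $\sup|\tilde K_m|_m>\eta$ is bounded in terms of $s,s',\eta$.*

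*(b) If $s\le(1-5\delta)S$, then*
$$\sup|\tilde K_m|_m\le C_1s+C2^{-(m-i)},\qquad \sup b_m\le1-5\delta+C2^{-(m-i)}.$$
*Here $C$ depends on $s'$, and $C=0$ if $P=0$.*

*Proof.* (a) Let $u_m=\sup|U|_m$. By (2.4) and Hardy's inequality for the decreasing rearrangement of $U$, we have $\sum u_m^2\lesssim s^2$.

Put $P_m=\tilde K_m-U\ge0$. Lemma 4(a) gives
$$P_m\Gamma_m^\chi P_m\le\|\chi Q_m^*P_mQ_m\chi\|\,P_m\le(1+Cu_m)P_m,$$
and therefore
$$P_{m+1}\le(3/\delta+Cu_m)P_m+(2/\delta)\,U\Gamma_mU .$$
Since $\sum u_m^2$ is bounded, a product of $n$ of these prefactors is $\lesssim(6/\delta)^n\le(L/2)^n$. Thus, as quadratic forms,
$$0\le P_m\lesssim(L/2)^{m-i}P+\sum_{i\le k<m}(L/2)^{m-k}\,U\Gamma_kU. \tag{3.1}$$
By (2.3), (2.4) and Lemma 4(c),
$$|U\Gamma_kU|_m\lesssim\min\big(L^{-2(m-k)}s^2,\ L^{2(m-k)}u_k^2\big)\lesssim L^{-(m-k)}u_k^{1/2}.$$

The Hilbert–Schmidt norm is monotone on positive forms. Also, an off-diagonal block of a positive form is bounded by the geometric mean of the two diagonal blocks. So (3.1) gives
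$$\sup_{x,y}|P_m|_m(x,y)\lesssim p_m:=2^{-(m-i)}+\sum_{i\le k<m}2^{-(m-k)}u_k^{1/2},\qquad \sum_mp_m^4\lesssim1 .$$
Interpolating with (2.6) restores the weight and gives $\sup|P_m|_m\lesssim p_m^{1/2}$. This proves (a).

(b) First take $P=0$ and omit the cutoffs. Let $\mathcal Q=(Q_k)_{i\le k<m}$, a row of operators with $\mathcal Q\mathcal Q^*\le G$. Only the part $F'$ of $F$ lying over a ball of radius two affects $\mathcal QF$ on the support of $U$. The function $u=\mathcal QF'$ lifts to $\mathbb R^4$, and $\|\nabla u\|_2\le\|F\|$. By Hölder's inequality and (1.1),
$$\|\mathcal Q^*U\mathcal Q\|\le s/S\le1-5\delta .$$

The flow without cutoffs is therefore
$$K_m^U=U+U\mathcal Q(1-\mathcal Q^*U\mathcal Q)^{-1}\mathcal Q^*U .$$
The $n$-th term of the Neumann series has range $(n+1)\ell_m$. Moreover $\|\mathcal Q^*U\varphi\|\lesssim\|U\varphi\|_{4/3}\lesssim s\ell_m\|\varphi\|_\infty$ for $\varphi\in\mathcal H_m(x)$. Locally, the embedding $H^8\to L^\infty$ factors through the Hilbert–Schmidt embedding $H^8\to H^3$. Hence
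$$\sup|K_m^U|_m\le C_1s,\qquad C_1=C_1(\delta,\rho). \tag{3.2}$$

Now include $Q_m$ in the row $\mathcal Q$. Then $(1-Q_m^*K_m^UQ_m)^{-1}$ is a diagonal block of $(1-\mathcal Q^*U\mathcal Q)^{-1}$, so $\|Q_m^*K_m^UQ_m\|\le1-5\delta$. Thus $b_m\le1-5\delta$, and the cutoffs are indeed equal to one.

For general $P$, put $D_m=L^{2(m-i)}|\tilde K_m-K_m^U|_{m,1}$. Lemma 4(b) and (2.3) give
$$D_m\le Cs'+C\sum_{i\le k<m}\eta_kD_k,\qquad \eta_k=1\wedge\sup(|\tilde K_k|_k+|K_k^U|_k).$$
By (a), $C\eta_k\le1$ for all but boundedly many $k$. Gronwall's inequality gives $D_m\lesssim2^{m-i}$, which proves (b). ∎

## 4. Local random operators

Let $Y$ be a translation-covariant operator-valued function of $\xi$, and put $Y^\circ=Y-\mathbb EY$. Let $Y^{(r)}$ be $Y$ with the noise resampled outside $B(0,r\ell_m)$. Define
$$\|Y\|_{m,p}=\big\||Y|_m(0)\big\|_{L^p}+\sup_{r\ge1}r^{20}\big\||Y-Y^{(r)}|_m(0)\big\|_{L^p}.$$
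Resampling outside a larger set changes $Y$ by at most twice as much, by comparison with a third copy. We also write
$$\langle\!\langle Y,Y'\rangle\!\rangle=\frac{\operatorname{Cov}(\langle1,Y1\rangle,\langle1,Y'1\rangle)}{|\mathbb T|},\qquad \mathfrak z(Y)=\max_{k\in\mathbb Z^4,\,|k|\le2}\big|\operatorname{Re}\big(\widehat{\mathbb EY}(k)-\widehat{\mathbb EY}(0)\big)\big|,$$
where $\widehat{\mathbb EY}$ is the symbol of the convolution operator $\mathbb EY$.

**Lemma 6.** *Let $j\ge m$ and $\ell_j\le1$.*

*(a) For fixed $p\ge2$, $\|Y^\circ\|_{j,p}\lesssim_p\|Y\|_{m,p}$. If $\|Y\|_{m,p}\le ap$ for all $p\ge2$, then, uniformly in $p$,*
$$\|Y^\circ\|_{j,p}\lesssim a\big(\sqrt p+pL^{-2(j-m)}\big).$$

*(b) Under the latter hypothesis, the function $\zeta(z)=\ell_m^{-4}\langle\theta_z,Y^\circ1\rangle$ satisfies $\||Y^\circ-\zeta|_j(0)\|_{L^p}\lesssim apL^{-(j-m)}$.*

*(c) Let $k\in\{2,3,4\}$ and $\|Y_1\|_{m,4},\dots,\|Y_k\|_{m,4}\le a$. Let $\ell\ge\ell_m$, and suppose the derivatives of order $n$ of $F(x_1,y_1,\dots,x_k,y_k)$ are $O(\ell^{-n}(1+\mathrm{diam}/\ell)^2)$, where $\mathrm{diam}$ is the diameter of the set of arguments. The joint cumulant of the kernels $Y_1(x_1,y_1),\dots,Y_k(x_k,y_k)$, tested against $F$, equals*
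$$c\int F(x,\dots,x)\,dx+O\big(a^k\ell_m^{2k-4}\,\ell_m/\ell\big),\qquad |c|\lesssim a^k\ell_m^{2k-4}.$$
*For $k=2$, $c=\langle\!\langle Y_1,Y_2\rangle\!\rangle$. If one argument of $F$ is confined to a ball of radius $r\ge\ell$, the error gains a factor $r^4$.*

*(d) $\mathfrak z(Y)\lesssim\|Y\|_{m,2}$. If $Y$ is symmetric, then*
$$|\mathbb EY-\widehat{\mathbb EY}(0)|_j\lesssim\mathfrak z(Y)+L^{-(j-m)}\|Y\|_{m,2}.$$

*Proof.* (a) The case $j=m$ is trivial. For $j>m$, insert the partition $\theta_z$ and group $z$ into cubes of side $\asymp\ell_m$. The normalised form on $\mathcal H_j(0)\times\mathcal H_j(y)$ becomes $n^{-1/2}$ times a sum of $O(n)$ Hilbert-valued variables, where $n=L^{4(j-m)}$. Each is bounded by $C\omega_j(0,y)^2$ times a local average of $|Y|_m$.

Expand each variable in its conditional expectations given the noise in balls of radii $2^h\ell_m$. The increments at level $h$ are smaller by a factor $2^{-20h}$, and they split into $O(2^{4h})$ families of independent variables. For $n$ independent centred Hilbert-valued variables $Z_i$, Rosenthal's inequality gives $\|\sum Z_i\|_{L^p}\lesssim_p\sqrt n\max\|Z_i\|_{L^p}$. If $\|Z_i\|_{L^p}\le ap$ for all $p$, Bernstein's inequality [PS] gives
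$$\Big\|\sum Z_i\Big\|_{L^p}\lesssim a(\sqrt{np}+p). \tag{4.1}$$
Sum over $h$ and over a net of points $y$. The resampling part of the norm follows from (2.3) for $r\ge4$, and from the triangle inequality for $r<4$.

(b) Repeat the proof after subtracting $\varphi(z)\psi(z)\langle\theta_z,Y^\circ1\rangle$ from $\langle\theta_z\varphi,Y^\circ\psi\rangle$. Each summand gains a factor $\ell_m/\ell_j$.

(c) Localise the $k$ operators at points $z_1,\dots,z_k$. If these points have diameter $r\ell_m$, they split into two groups at distance at least $r\ell_m/3$. Replace the localised operators by their conditional expectations on balls of radius $r\ell_m/7$. The groups become independent, so the cumulant vanishes. The original cumulant is therefore $O(a^k\ell_m^{2k}(1+r)^{-20})$ on normalised test functions. Now expand $F$ at $(z_1,\dots,z_1)$ and integrate.

(d) Localise $\mathbb EY$ at $z$, and expand both test functions to second order at $z$. The terms of total order at least three have normalised size $L^{2(j-m)}L^{-3(j-m)}\|Y\|_{m,2}$. After integration in $z$, the other terms form a constant-coefficient operator of order two. Its first-order part vanishes if $Y$ is symmetric. Testing on plane waves shows that its second-order coefficients, which are $O(\|Y\|_{m,2})$, are comparable to $\mathfrak z(Y)$ up to an error $O(\ell_m\|Y\|_{m,2})$. ∎

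## 5. Control of the random flow

Define
$$\mu_j=\widehat{\mathbb EK_j}(0),\qquad g_j=\langle\!\langle K_j,K_j\rangle\!\rangle,\qquad h_j=\langle\!\langle V,K_j\rangle\!\rangle .$$
Then $\mu_0=-\nu$ and $g_0=h_0=\lambda^2g$. Gaussian integration by parts in the spatial mean of $\xi$ gives
$$-\partial_\nu\mathbb E\langle f,K_jf\rangle=g_0^{-1}\operatorname{Cov}(\langle1,V1\rangle,\langle f,K_jf\rangle),\qquad -\partial_\nu\mu_j=h_j/g_0. \tag{5.1}$$

Fix $M\ge1$. Call $\nu$ *admissible up to $j$* if $\ell_m^2|\mu_m|\le M\sqrt g$ for all $m\le j$. Write $O^*(a)$ for $O(a\log^C(1/g))$. For a random operator, "$O^*(a)$ at scale $m$" refers to $\|\cdot\|_{m,p}$ for every fixed $p$.

**Proposition 7.** *There are constants $\Lambda$ and $C_0$, with $C_0$ independent of $M$ and $\Lambda$, such that the following hold uniformly in $j\le J$ and in $\nu$ admissible up to $j$. Here $N$ is any fixed number.*

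*(i) $\|1\wedge|K_j|_j(0)\|_{L^p}\le\Lambda\sqrt{gp}$ and $\|N_j\|_{j+1,p}\lesssim\Lambda^2gp$ for all $p\ge2$.*

*(ii) $\||K_j^\circ|_j(0)\|_{L^p}\le C_0\sqrt{gp}+C\Lambda^2gp$ for $2\le p\le N/g$.*

*(iii) $g_j=(1+o(1))\hat g_j$ and $h_j/g_0=(1+o(1))(\hat g_j/g_0)^{1/4}$. Moreover $|\mathbb EK_j-\mu_j|_m=O^*(g)$ for $m\ge j$ with $\ell_m\le1$.*

*(iv) There is $s'=s'(N,\Lambda)$ with the following property. Fix $s,\tau,n,R>0$, let $x\in\mathbb T$, and put $i=\max(j-n,0)$. Outside an event of probability at most*
$$\exp\big(-(1-\tau)s^2/2\hat g_j\big)+\varepsilon^N,$$
*there is an $(s,s')$-seed at scale $i$ whose flow satisfies $|K_m-\tilde K_m|_m\le\tau$ on $B(x,R\ell_j)$ for all $i\le m\le j$.*

*Proof.* We use induction on $j$. The hypothesis, for all $m<j$, is the first bound of (i) together with
$$g_m\le2g/\gamma,\qquad |\mathbb EK_m-\mu_m|_m\le\sqrt g .$$
At scale $0$ these bounds and (ii) are standard Gaussian estimates. The constant $\Lambda$ is chosen in Step 5. Every smallness condition on $\varepsilon$ below is independent of $j$.

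**Step 1. Locality.** Put $a_p=\Lambda\sqrt{gp}$ and $d_m(r)=\|1\wedge|K_m-K_m^{(r)}|_m(0)\|_{L^p}$. For large $r$, $V$ is unchanged near the origin. So (2.3) and Lemma 4(b) give, for some $c>0$,
$$d_m(r)\lesssim\sum_{k<m}L^{2(m-k)}\Big(d_k(L^{m-k}r/4)+a_pe^{-c\sqrt{L^{m-k}r}}\Big).$$
Since $L/4\ge4$, induction on $m$ gives $d_m(r)\le a_pe^{-c\sqrt r}$ for $r\ge r_0$, where $r_0$ is a constant. Lemma 4(b) and the Cauchy–Schwarz inequality now give
$$\|N_m\|_{m+1,p}\lesssim\Lambda^2gp\qquad(m<j,\ p\ge2). \tag{5.2}$$
In particular, the first bound of (i) implies the second. By Lemma 6(a) and $J\le1/g$, we also have the crude bound $\|K_m^\circ\|_{m,p}\lesssim\Lambda^2p$ for $m\le j$.

**Step 2. Gaussian approximation.** Let $n_*=\lceil100\log_L(1/g)\rceil$. For $1\le m\le j$, put $i_0=\max(m-n_*,0)$ and $X=K_{i_0}^\circ$. If $i_0=0$, let $\zeta=X=\lambda_\varepsilon\xi_\varepsilon$. Otherwise let $\zeta$ be the function associated with $X$ by Lemma 6(b). Then
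$$K_m^\circ=\zeta+(X-\zeta)+\sum_{i_0\le k<m}N_k^\circ,\qquad \big\||X-\zeta|_m(0)\big\|_{L^p}\le g^{99}p. \tag{5.3}$$

Let $\ell_m\le\ell\le1$. For $|f|\le1$ supported in a ball of radius $O(\ell)$, put $\zeta_f=\ell^{-2}\int f\zeta$. If $i_0=0$, this is Gaussian with variance at most $g_0\ell^{-4}\|f\|_2^2$.

Suppose $i_0\ge1$. The covariance function of $\zeta$ has integral $g_{i_0}$ and is $O(\ell_{i_0}^{-4}(1+d/\ell_{i_0})^{-20})$. Hence
$$\operatorname{Var}\zeta_f=g_{i_0}\ell^{-4}\|f\|_2^2+O(g^{99}\ell\|\nabla f\|_\infty). \tag{5.4}$$
We claim that $\zeta_f=\zeta_f'+\zeta_f''$, where
$$\|\zeta_f''\|_{L^p}\le g^{10}\quad(p\lesssim1/g),\qquad \log\mathbb Ee^{t\zeta_f'}=\tfrac12t^2\operatorname{Var}\zeta_f+o(1)\quad(t\in\mathbb C,\ |t|\le g^{-2}). \tag{5.5}$$

To prove this, let $\varrho=\ell/\ell_{i_0}\ge g^{-100}$. Replace $\ell_{i_0}^2\zeta(z)$ by its conditional expectation given the noise in $B(z,\varrho^{1/8}\ell_{i_0})$. Truncate it at height $\varrho^{1/20}$, and recentre. This defines $\zeta_f'$. Bounding the truncation error by the moment of order $100p$, we get $\|\zeta_f''\|_{L^p}\lesssim\varrho^2(p\varrho^{-5/2}+\varrho^{-3})$.

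We now use the following bound [FMN, Ch. 9]. If $n$ variables bounded by $a$ have a dependency graph of maximal degree less than $D$, then the $r$-th cumulant of their sum is at most $2^{r-1}r^{r-2}nD^{r-1}a^r$ in absolute value. Here $n\lesssim\varrho^4$, $D\lesssim\varrho^{1/2}$ and $a\lesssim\varrho^{-2+1/20}$. The cumulants of order at least three thus contribute $O(n(Da|t|)^3)=o(1)$. This proves (5.5).

By (5.5), $\|\zeta_f\|_{L^p}\lesssim\sqrt{p(g+\operatorname{Var}\zeta_f)}$ for $p\lesssim1/g$. Expand a smooth localisation of $\zeta$ in a Fourier series at scale $\ell_m$. By (5.4), its normalised coefficient of index $k$ has $L^p$ norm
$$\lesssim\sqrt{gp(1+|k|)}, \tag{5.6}$$
with a constant independent of $\Lambda$ and $M$. These bounds are square-summable with the $H^{-8}$ weights, so $\||\zeta|_m(0)\|_{L^p}\lesssim\sqrt{gp}$.

By (5.2) and Lemma 6(a), the last sum in (5.3) contributes at most $C\Lambda^2g(n_*\sqrt p+p)$. This proves (ii). Together with (5.2) and admissibility, it also gives $\|K_m\|_{m,p}\lesssim_p\sqrt g$ for $m<j$.

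**Step 3. The coupling constants.** In this step constants may depend on $\Lambda$ and $M$. For every $m<j$, Lemma 6(c,d) gives
$$|g_{m+1}-g_m|+|h_{m+1}-h_m|\lesssim g^{3/2},\qquad \mathfrak z(N_m)\lesssim g. \tag{5.7}$$
We sharpen this when $m>n_*$ and $\ell_m\le g^{100}$. These conditions exclude only $O(\log(1/g))$ values of $m$.

Put $n=\lceil\log_L(1/g)\rceil$ and
$$X=K^\circ_{m-n_*},\qquad X'=K^\circ_{m-n},\qquad \Gamma=\Gamma_m,\qquad \Theta=\sum_{m-n\le k<m}\Gamma_k .$$
For $m-n\le k\le m$ we have $K_k=\mathbb EK_k+X+O^*(g)$ at scale $k$. By Lemmas 4(c) and 6(a), at scale $m$,
$$K_m=\mathbb EK_m+X'+(X\Theta X)^\circ+\sum_{m-n\le k<m}\big((\mathbb EK_k)\Gamma_kX+X\Gamma_k\mathbb EK_k\big)+O^*(g^{3/2}). \tag{5.8}$$

Insert this into $N_m=K_m\Gamma K_m+K_m\Gamma K_m\Gamma K_m+O(g^2)$. In the terms of order $g^{3/2}$, replace $X'$ by $X$. If a product begins or ends with a deterministic factor, then some $\Gamma_k$ acts directly on a test function, since convolutions commute. By (2.2), its contributions to $\mathfrak z$ and to $\langle\!\langle\cdot,\cdot\rangle\!\rangle$ are negligible. Up to such products and an error $O^*(g^2)$,
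$$N_m\equiv X'\Gamma X'+XTX+X\Gamma X\Gamma X+X\Gamma(X\Theta X)^\circ+(X\Theta X)^\circ\Gamma X. \tag{5.9}$$
Here $T$ is a deterministic convolution kernel of size $O(\ell_m^{-2})$, smooth at scale $\ell_m$.

We evaluate these terms with Lemma 6(c). The field $X'$ is local at scale $g\ell_m$, and $X$ is local at scale $g^{100}\ell_m$. The kernel $\Theta$ has size $O(g^{-2}\ell_m^{-2})$ and is smooth at scale $g\ell_m$.

For the first two terms of (5.9), the test function defining $\mathfrak z$ contains the factor $\cos(k\cdot(x_1-y_2))-1$, which vanishes on the diagonal. They therefore contribute $O(g^2)$. The means of the cubic terms are third cumulants of $X$, which are negligible. Thus
$$\mathfrak z(N_m)=O^*(g^2). \tag{5.10}$$

Next, $\langle\!\langle X',X'\Gamma X'\rangle\!\rangle$ and $\langle\!\langle V,X'\Gamma X'\rangle\!\rangle$ are third cumulants, of size $O(g^{7/2})$. In every other covariance we may replace $X'$ by $X$, at a cost $O^*(g^{5/2})$. Third and fourth cumulants of $X$ and $V$ are negligible, so Wick's rule applies with white-noise covariances $g_{m-n_*}$ and $h_{m-n_*}$. By (5.7), these equal $g_m$ and $h_m$ up to $O^*(g^{3/2})$.

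In a cubic term, the contraction of two adjacent factors is negligible by (2.2). Only the contraction of the outer pair remains. With $I=\int(\Gamma^2+2\Gamma\Theta)\,dx$, where the products are pointwise products of kernels, we obtain up to $O^*(g^{5/2})$:
$$\langle\!\langle K_m,N_m\rangle\!\rangle=g_m^2I+2g_m^2\!\int\Gamma\Theta,\qquad \langle\!\langle N_m,N_m\rangle\!\rangle=2g_m^2\!\int\Gamma^2,\qquad \langle\!\langle V,N_m\rangle\!\rangle=g_mh_mI .$$
By Plancherel's theorem, scaling and Frullani's integral,
$$I\to\frac1{8\pi^2}\int_0^\infty\big[(1-\Phi(Lu))^2-(1-\Phi(u))^2\big]\frac{du}u=\frac{\log L}{8\pi^2}.$$
Consequently
$$g_{m+1}-g_m=\frac{\log L}{2\pi^2}\,g_m^2+o(g^2),\qquad h_{m+1}-h_m=\frac{\log L}{8\pi^2}\,g_mh_m+o(g^2).$$

There are at most $1/g$ steps, and the excluded ones contribute $o(g)$ in total by (5.7). Summing the increments of $1/g_m$ and of $\log h_m$ gives the first two assertions of (iii). The third follows from Lemma 6(d), (5.7) and (5.10). This recovers the last two induction hypotheses at scale $j$.

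**Step 4. Proof of (iv).** Take $p=(N+1)/g$. A random variable exceeds $e$ times its $L^p$ norm with probability at most $\varepsilon^{N+1}$. Fix a small $\tau'$ and a large $R'$, and let $\mathcal B=B(x,R'\ell_j)$. Let $0\le\phi\le1$ be a smooth cutoff equal to one on $2\mathcal B$ and supported in $3\mathcal B$.

Suppose $i\ge1$, and use (5.3) with $m=i$. For a large fixed $n_1$, let $P'$ be the sum of those $N_k$ in (5.3) with $k\ge i-n_1$. Then $P'\ge0$. By (5.2) and Lemma 6(a),
$$\big\||K_i-\zeta-P'|_i(0)\big\|_{L^p}\le C\Lambda^2(N+1)L^{-2n_1}+o(1).$$
For $n_1$ large, we thus have $|K_i-\zeta-P'|_i\le\tau'$ on $\mathcal B$, outside probability $O(\varepsilon^{N+1})$.

For each $k\ge i-n_1$, the ball $4\mathcal B$ contains a number of $\ell_k$-cubes that is bounded as $\varepsilon\to0$. Apply the scalar form of the argument leading to (4.1). It gives
$$\Big\|\ell_{k+1}^{-4}\int_{4\mathcal B}|N_k|_{k+1}\Big\|_{L^p}\le C\Lambda^2(N+1)+o(1),$$
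where $C$ does not depend on that number. By (2.3), the operator $P=\phi P'\phi$ therefore satisfies $|P|_{i,1}\le s'$ outside probability $O(\varepsilon^{N+1})$. Here $s'$ is independent of $n,n_1,R'$. By (2.6), $|P-P'|_i\le\tau'$ on $\mathcal B$ if $R'$ is large.

Expand $\phi\zeta$ in a Fourier series on a cube containing $3\mathcal B$. Let $U$ be the sum of the modes of index $|k|\le k_0$, extended by zero. By (5.6), if $k_0$ is large, then $|\zeta-U|_i\le\tau'$ on $\mathcal B$ outside probability $O(\varepsilon^{N+1})$.

The norm $\|U\|_2$ is the supremum of $\int f\phi\zeta$ over a finite-dimensional unit sphere of $L^2$. Each of these variables has variance at most $(1+o(1))\hat g_j$. A finite net, Chernoff's bound and (5.5) give
$$\mathbb P(\|U\|_2>s)\le\exp\big(-(1-\tau)s^2/2\hat g_j\big)+O(\varepsilon^{N+1}).$$

We have found a seed with $|K_i-\tilde K_i|_i\le3\tau'$ on $\mathcal B$. If $i=0$, the same holds with $P=0$ and $U=\rho_\varepsilon*U'$, where $U'$ is the Fourier truncation of $\lambda_\varepsilon\phi\xi$.

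Finally, consider $\sup_y\omega_j(x,y)^{1/100}(1\wedge|K_m-\tilde K_m|_m(y))$. By Lemma 4(b), it grows by at most a constant factor in each of the at most $n$ steps. Choosing $\tau'$ small and $R'$ large proves (iv).

**Step 5. Closing the induction.** Put $t_*=\Lambda^{-2}$. If $gp\le t_*^2$, then (ii), (iii) and admissibility give $\||K_j|_j(0)\|_{L^p}\le C\sqrt{gp}$, with $C$ independent of $\Lambda$.

For each of the finitely many dyadic $t\in[t_*/2,\,1\wedge C_1S]$, apply (iv) and Lemma 5(b) with $s=t/2C_1$, $n$ large and $\tau$ small. This gives
$$\mathbb P(|K_j|_j(0)>t)\le\exp(-t^2/16C_1^2\hat g_j)+\varepsilon .$$
Hence $\mathbb P(1\wedge|K_j|_j(0)>t)\le2e^{-ct^2/g}$ for all $t\ge t_*$, with $c$ independent of $\Lambda$. So for $gp\ge t_*^2$,
$$\|1\wedge|K_j|_j(0)\|_{L^p}\le t_*+C\sqrt{gp}\le(1+C)\sqrt{gp}.$$
Choose $\Lambda$ larger than the constants in these two ranges of $p$. This proves (i). ∎

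By (i), if $\nu$ is admissible up to $j$, then
$$\ell_{j+1}^2\mu_{j+1}=L^2\,\ell_j^2\mu_j+O(g). \tag{5.11}$$

## 6. Removing the cutoff

In this section $\nu$ is admissible up to $J$. Write $a\prec a'$ if, for all fixed $c,N>0$, we have $a\le\varepsilon^{-c}a'$ outside an event of probability $\varepsilon^N$. Proposition 7(ii,iii) gives $\max_j\sup|K_j|_j\prec1$.

Apply Proposition 7(iv) with $s=(1-5\delta)S$, and then Lemma 5(b). This gives
$$\mathbb P\Big(\sup_{B(x,\ell_j)}b_j>1-4\delta\Big)\le2\exp\Big(-\frac{(1-11\delta)S^2}{2\hat g_j}\Big)\le\varepsilon^\gamma\Big(\frac{\ell_j}{\ell_J}\Big)^{8/3}. \tag{6.1}$$
The last inequality uses $1/\hat g_j=1/\hat g_J+(2\pi^2)^{-1}\log(\ell_J/\ell_j)$, the identity $S^2/4\pi^2=8/3$, and the choice of $\delta$.

### 6.1 Approximate solutions

Given a smooth function $v$, define
$$w_J=v,\qquad w_j=w_{j+1}+\Gamma_j^\chi K_{j+1}w_{j+1},\qquad w=w_0 .$$
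By (2.5), $K_jw_j=Vw$ for every $j$. Thus $w=v+\sum_{j<J}\Gamma_j^\chi Vw$, and
$$Hw=G^{-1}v-\Phi_JK_Jv+r,\qquad r=\sum_{j<J}r_j,\qquad r_j=-G^{-1}Q_j(1-\chi_j^2)Q_j^*K_jw_j. \tag{6.2}$$

**Lemma 8.** *(a) $\max_j\sup_x\|w_j\|_{j;x}\prec\|v\|_{C^8}$, simultaneously for all $v$.*

*(b) Fix $\kappa>0$, and let $K'$ be the flow started from $V+\Upsilon$. Then $\sup|K_j-K_j'|_j\prec\ell_j^2\|\Upsilon\|_\infty$, simultaneously for all $j\le J$ and all $\Upsilon$ with $\ell_j^2\|\Upsilon\|_\infty\le\varepsilon^\kappa$.*

*Proof.* Combine Proposition 7(iv), with $s$ large, Lemma 5(a) and a union bound. For given $\eta,N$ this produces a number $n_0$ such that, for all fixed $n,R$, the following holds outside probability $\varepsilon^N$:

> For every $x$ and every $j\le J$, at most $n_0$ indices $k\in[j-n,j]$ satisfy $\sup_{B(x,R\ell_j)}[K_k]_k>\eta$.

The number $n_0$ does not depend on $n$ or $R$.

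For (a), put $d_m(x)=\|w_m\|_{m;x}$ and $D=\|v\|_{C^8}$, and order the scales downwards. For (b), put $d_m=\ell_m^{-2}|K_m-K_m'|_m$ and $D=\|\Upsilon\|_\infty$, and order them upwards. Lemma 4(d), respectively Lemma 4(b) and (2.3), gives
$$d_m(x)\le CD+C\sum_{k\text{ before }m}\ \sup_{y\in B(x,2\ell_{k\vee m})}\eta_k(y)\,\sup_z\omega_{k\vee m}(y,z)^{1/100}d_k(z), \tag{6.3}$$
where $\eta_k=\eta+[K_k]_k+[K_{k-1}]_{k-1}$, the last term being omitted for $k=0$. In case (b) we used $[K_k-K_k']_k\le\eta$, which follows from the bound being proved at the earlier scales.

Fix $c>0$, smaller than $\kappa$ in case (b). We show by induction that $\sup d_m\le C_2L^{ct}D$, where $t$ is the position of $m$ in the ordering.

Fix $x$. Consider the window of the last $n$ indices ending at $m$, and let $j'$ be its largest index. For $k$ in the window put $D_k=\sup_y\omega_{j'}(x,y)^{1/100}d_k(y)$. In (6.3), the indices before the window contribute at most $C_cC_2L^{c(t-n)}D$ to $D_k$. The points outside $B(x,R\ell_{j'})$ contribute at most $Cne^{-\sqrt R/100}C_2L^{ct}D$. Gronwall's inequality inside the window yields
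$$d_m(x)\le(1+C\eta)^nC^{n_0+1}\Big(C+C_cC_2L^{c(t-n)}+Cne^{-\sqrt R/100}C_2L^{ct}\Big)D .$$
Choose $\eta$ so that $1+C\eta\le L^{c/2}$. Then choose $n$, $R$ and $C_2$ large, in that order. This closes the induction. The lemma follows because $L^J\le1/\varepsilon$. ∎

### 6.2 Spectral averaging

The residual $r$ need not be small in $L^2$, and $H$ need not be positive. We control $r$ by shifting the noise slightly on its support. Put $\kappa=\gamma/100$.

**Proposition 9.** *There is a function $W\ge\varepsilon^\kappa$, depending on $\xi$ and with $\|W\|_2\le1$, that has the following properties. Put $\mathcal W=\lambda_\varepsilon\rho_\varepsilon*W$.*

*(a) The total variation distance between the laws of $\xi+\alpha W$ and $\xi$ tends to zero, uniformly in $\alpha\in[0,1]$.*

*(b) With probability tending to one, simultaneously for all $v$,*
$$\|\mathcal W^{-1/2}r\|_2\le\varepsilon^{\gamma/2}\ell_J^{-2}\|v\|_{C^8},\qquad \|\mathcal W^{1/2}w\|_2\le\varepsilon^{\kappa/3}\|v\|_{C^8}.$$

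*Proof.* By (6.1) and a union bound, with probability tending to one, $\chi_j\equiv1$ at every scale with $\ell_j>\varepsilon^{2\kappa}$. We consider only the other scales $j<J$.

Take nested dyadic partitions $\mathcal P_j$ of $\mathbb T$ into cubes of side $\asymp\varepsilon^{-\kappa}\ell_j$. Let $\Pi_j$ be the operator of averaging on these cubes, and let $b_j'$ be $b_j$ computed from the noise $\xi-\Pi_j\xi$. Let $\Sigma_j$ be the union of the cubes of $\mathcal P_j$ within distance $\varepsilon^{-\kappa}\ell_j$ of $\{b_j'>1-\frac72\delta\}$. Define
$$W=\varepsilon^\kappa\Big(1+\sum_{j:\,\Sigma_j\ne\emptyset}|\Sigma_j|^{-1/2}1_{\Sigma_j}\Big).$$
Then $\|W\|_2\lesssim\varepsilon^\kappa/g$.

(a) Order the orthogonal components of $\xi$ from fine to coarse:
$$(1-\Pi_0)\xi,\quad(\Pi_0-\Pi_1)\xi,\quad\dots,\quad\Pi_{\rm last}\xi .$$
The set $\Sigma_j$ depends only on $(1-\Pi_j)\xi$, while $1_{\Sigma_j}$ lies in the range of $\Pi_j$. So each component of $W$ depends only on earlier components of $\xi$.

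Conditionally on the first component, $\xi\mapsto\xi+\alpha W$ is therefore a triangular, volume-preserving bijection of a finite-dimensional space. Also $\mathbb E\langle\xi,W\rangle=0$. The relative entropy of the shifted law is thus $\frac12\alpha^2\mathbb E\|W\|_2^2$, which tends to zero. Pinsker's inequality gives (a).

(b) Gaussian tail bounds give $\ell_j^2\|\lambda_\varepsilon\rho_\varepsilon*\Pi_j\xi\|_\infty\prec\varepsilon^{2\kappa}$. By Lemma 8(b), with probability tending to one, for all $j$,
$$\{\chi_j<1\}\subset\{b_j'>1-\tfrac72\delta\}\subset\{b_j>1-4\delta\}.$$
By (6.1) and Markov's inequality, again with probability tending to one,
$$|\Sigma_j|\le\varepsilon^{\gamma-5\kappa}(\ell_j/\ell_J)^{8/3}\quad\text{for all }j. \tag{6.4}$$

On the support of $r_j$ we have $\mathcal W\ge\lambda_\varepsilon\varepsilon^\kappa|\Sigma_j|^{-1/2}$. Moreover, Lemma 8(a) gives
$$\|r_j\|_2\prec\ell_j^{-2}|\Sigma_j|^{1/2}\|v\|_{C^8}.$$
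For $j\ge1$ this uses $\|G^{-1}Q_j\|\lesssim\ell_j^{-1}$. For $j=0$ it uses the $L^2$ boundedness of $G^{-1}Q_0(1-\chi_0^2)Q_0^*$. That follows from Cauchy–Schwarz and
$$\int_0^\infty\big(\|t^2G^{-1}q_tu\|_2^2+\|q_tu\|_2^2\big)\frac{dt}t\lesssim\|u\|_2^2 .$$

Therefore
$$\|\mathcal W^{-1/2}r_j\|_2^2\prec\varepsilon^{-\kappa}\ell_j^{-4}|\Sigma_j|^{3/2}\|v\|_{C^8}^2 .$$
On inserting (6.4), the powers of $\ell_j$ cancel. Summing over $j$ gives the first bound. The second follows from $\|\mathcal W^{1/2}w\|_2^2\prec\|W\|_1\|v\|_{C^8}^2$. ∎

Let $\alpha$ be uniform on $[0,1]$ and independent of $\xi$, and put $H_\alpha=H-\alpha\mathcal W$. By (a), it suffices to prove statements of convergence in law, or in probability to a constant, for $H_\alpha$ in place of $H$.

For $\operatorname{Im}z\ge0$ and real $\varphi$, the function $\alpha\mapsto\langle\varphi,(H_\alpha-z)^{-1}\varphi\rangle$ is the Stieltjes transform of a positive measure of mass $\|\mathcal W^{-1/2}\varphi\|_2^2$. The Stieltjes transform of a measure of mass $m$ exceeds $t$ in modulus on a set of length $O(m/t)$. By polarisation and scaling, for $\varphi,\psi$ independent of $\alpha$,
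$$\mathbb E_\alpha\big|\langle\varphi,(H_\alpha-z)^{-1}\psi\rangle\big|^{1/2}\lesssim\big(\|\mathcal W^{-1/2}\varphi\|_2\,\|\mathcal W^{-1/2}\psi\|_2\big)^{1/2}. \tag{6.5}$$

**Corollary 10.** *Suppose $\ell_J\ge g$. There is $c>0$ such that, on an event of probability tending to one, every real smooth pair $f,v$ with $v=Gf+G_{\ge J}K_Jv$ satisfies*
$$\mathbb E_\alpha\big|\langle f,H_\alpha^{-1}f\rangle-\langle f,Gf\rangle-\langle Gf,K_Jv\rangle\big|^{1/2}\le\varepsilon^c\big(\|v\|_{C^8}+\|f\|_\infty\big).$$

*Proof.* By (6.2), $Hw=f+r$. Put $r'=r-\alpha\mathcal Ww$, so that $H_\alpha w=f+r'$. Then
$$\langle f,H_\alpha^{-1}f\rangle=\langle f,w\rangle-\langle w,r'\rangle+\langle r',H_\alpha^{-1}r'\rangle,$$
$$\langle f,w\rangle=\langle f,Gf\rangle+\langle Gf,K_Jv\rangle+\langle Gf,r\rangle .$$
Bound $\langle w,r'\rangle$ and $\langle Gf,r\rangle$ by Cauchy–Schwarz with weight $\mathcal W$ and Proposition 9(b). Expand the quadratic term and apply (6.5) with $\varphi,\psi\in\{r,\mathcal Ww\}$. ∎

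## 7. Proofs of the theorems

### Proof of Theorem 1

Take $\gamma=\min(1,\lambda^{-2}-(2\pi^2)^{-1})$ and $M=1$. Let $J_1$ be the largest index with $\ell_{J_1}\le1/\log(1/g)$. Then (2.1) holds, and $\hat g_{J_1}/g_0\to\sigma^2$.

**The constant $\nu_\varepsilon$.** Suppose a closed interval of values of $\nu$ is admissible up to $j$ and is mapped onto $[-\sqrt g,\sqrt g]$ by $\ell_j^2\mu_j$. By continuity and (5.11), it has a subinterval with the same property at $j+1$. Such an interval exists for $j=0$. So there is $\nu_\varepsilon$, admissible up to $J_1$, with $\mu_{J_1}=0$. Solving (5.11) backwards gives
$$\ell_j^2|\mu_j|\lesssim g\qquad(j\le J_1). \tag{7.1}$$
In particular $\nu_\varepsilon=O(g\varepsilon^{-2})$.

**(a)** Take $J=J_1$, so that powers of $\ell_J^{-1}$ are absorbed in $O^*$. By (5.3) and Proposition 7, in probability and as operators $H^8\to H^{-8}$,
$$K_J=O^*(\sqrt g),\qquad K_J-\zeta=O^*(g).$$
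The operator $G_{\ge J}:H^{-8}\to H^{11}$ has norm $O^*(1)$. So the equation $v=Gf+G_{\ge J}K_Jv$ is solved by a Neumann series in $H^{11}\subset C^8$, and
$$\langle Gf,K_Jv\rangle=\langle f,G\zeta Gf\rangle+O^*(g)\|f\|_{H^9}^2 .$$

Apply Corollary 10 and polarisation to the real Fourier basis. The errors grow at most polynomially in the frequencies. Summing their half-moments shows that $\lambda_\varepsilon^{-1}(H_\alpha^{-1}-G-G\zeta G)\to0$ in probability in $H^{-s}(\mathbb T\times\mathbb T)$, for large $s$.

By (5.4) and (5.5) with $\ell=1$, and Proposition 7(iii), the finite-dimensional laws of $\lambda_\varepsilon^{-1}\zeta$ converge to those of $\sigma\xi$. The bound (5.4) also gives tightness in $H^{-8}$. This proves (a).

**(b)** Fix $E\in\mathbb R$. Take $\nu=\nu_\varepsilon-E$, and choose $J$ with $\ell_J\asymp g^{1/3}$. As long as $\nu$ stays admissible, (5.1) and Proposition 7(iii) show that moving it by $O(1)$ changes $\ell_j^2\mu_j$ by $O(g^{2/3})$. By (7.1) and continuity, $\nu$ is therefore admissible up to $J$, and $\mu_J\to ZE$.

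Decompose $G_{\ge J}=\sum_{m\ge J}Q_mQ_m^*$, ending with a single piece at a scale of order one. With $K'=K_J-\mu_J$, Schur's test gives
$$\|Q_m^*K'Q_k\|\lesssim(\ell_k/\ell_m)\sup|K'|_m\qquad(J\le m\le k).$$
By Lemma 6(a) and Proposition 7, $|K'|_m(x)=O(\sqrt g)$ in every fixed $L^p$. Hence these suprema are all $O(g^{2/5})$ with probability tending to one. It follows that
$$T_\varepsilon:=G_{\ge J}^{1/2}K_JG_{\ge J}^{1/2}\longrightarrow ZE\,G\quad\text{in operator norm, in probability.} \tag{7.2}$$

Suppose $ZE\notin\operatorname{spec}(1-\Delta)$, and let $f$ be a real trigonometric polynomial. Write $Gf=G_{\ge J}^{1/2}f_J$, so that $f_J\to G^{1/2}f$. The function $v=G_{\ge J}^{1/2}(1-T_\varepsilon)^{-1}f_J$ solves the equation in Corollary 10, and $\|v\|_{C^8}\le g^{-C}$ with probability tending to one. Hence, in probability,
$$F_\varepsilon(E):=\langle f,(H_\varepsilon-E)^{-1}f\rangle\to\langle f,(1-\Delta-ZE)^{-1}f\rangle .$$

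The function $(F_\varepsilon+i)^{-1}$ is analytic and bounded by one in the upper half-plane. The Poisson formula and dominated convergence extend the convergence to nonreal $z$. Polarisation and density complete the proof. ∎

### Proof of Theorem 2

Let $f$ be real and smooth, let $z_\varepsilon$ be bounded with $\operatorname{Im}z_\varepsilon>0$, and put $u=(H_\varepsilon-z_\varepsilon)^{-1}f$. We first prove that
$$\frac{|\langle f,u\rangle|}{1+\|u\|_2}\to0\quad\text{in probability.} \tag{7.3}$$

Fix a large number $Z_*$, and choose $J$ so that $\hat g_J/g_0\to Z_*^4$. Since $\lambda\ge\sqrt2\,\pi$, condition (2.1) holds with $\gamma=1/(2\lambda^2Z_*^4)$, and $\ell_J\le\varepsilon^\gamma$. Next fix a large $M$.

**Choice of a scale.** We find $j\le J$ and a constant $\nu'$ whose flow satisfies
$$\ell_j^2|\mu_j|\ge M\sqrt g,\qquad |\nu'-\nu_\varepsilon|\le3|\mu_j|/Z_* . \tag{7.4}$$

* Suppose $\nu_\varepsilon$ is not admissible up to $J$. Take $\nu'=\nu_\varepsilon$, and let $j$ be the first index at which admissibility fails. If $j\ge1$, then by (5.11) $\nu'$ is admissible up to $j$ with constant $2L^2M$. If $j=0$, no flow is needed below: $w=f$ and $r=0$.
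* Otherwise, increase $\nu$ from $\nu_\varepsilon$ until equality first holds in one of the admissibility conditions, and call this value $\nu'$. By (5.11), equality occurs at $j=J$. Along the way $-\partial_\nu\mu_J=Z_*+o(1)$, which gives (7.4).

Apply Section 6 with the constant $\nu'$, last scale $j$ and $v=f$. For $y=-w/\mu_j$, equation (6.2) becomes
$$H_\varepsilon y=f-\vartheta-\frac r{\mu_j},\qquad \vartheta=f-\frac{\Phi_jK_jf}{\mu_j}+\frac{G^{-1}f}{\mu_j}-\frac{\nu'-\nu_\varepsilon}{\mu_j}\,w. \tag{7.5}$$

**The size of $\vartheta$.** By Proposition 7(ii,iii) and (7.4), the sum of the first three terms of $\vartheta$ has expected $L^2$ norm at most $C_fC_0/M+o(1)$.

The last term occurs only when $j=J$, and we must estimate $\|w\|_2$. Put $\Gamma^\chi=\sum_{k<J}\Gamma_k^\chi$. Let tildes refer to a second value of $\nu$. The identities $w=f+\Gamma^\chi Vw$ and $Vw=K_Jf$ give
$$\langle f,(K_J-\tilde K_J)f\rangle=\langle(V-\tilde V)w,\tilde w\rangle+\langle Vw,(\Gamma^\chi-\tilde\Gamma^\chi)\tilde V\tilde w\rangle .$$
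Divide by the difference of the two constants and let it tend to zero. By Lemma 8(b), the difference quotients of $\chi_k$ are $\prec\ell_k^2$. In the limit they vanish outside $\{b_k\ge1-3\delta\}$. Using $Vw=K_kw_k$ and Lemma 8(a), we get
$$\Big|\partial_\nu\langle f,K_Jf\rangle+\|w\|_2^2\Big|\prec\sum_{k<J}\big|\{b_k\ge1-3\delta\}\big| .$$
By (6.1), the right side has expectation $O(\varepsilon^\gamma)$.

By Lemma 4(b), the map $\nu\mapsto\langle f,K_Jf\rangle$ has a deterministic Lipschitz constant $\varepsilon^{-C}$. Its derivative therefore exists almost surely, and the exceptional event contributes negligibly to the expectation of that derivative. By (5.1) and Lemma 6(c), on an event $\mathcal E$ of probability tending to one,
$$\mathbb E\big[\|w\|_2^2\,1_{\mathcal E}\big]\le\frac{h_J}{g_0}\|f\|_2^2+o(1)=Z_*\|f\|_2^2+o(1).$$
Together with (7.4), this gives
$$\mathbb E\big[\|\vartheta\|_2\,1_{\mathcal E}\big]\le C_fC_0/M+3Z_*^{-1/2}\|f\|_2+o(1). \tag{7.6}$$

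**Proof of (7.3).** By Proposition 9(a), we may take $u=(H_\varepsilon-\alpha\mathcal W-z_\varepsilon)^{-1}f$. Pairing (7.5) with $u$ gives
$$\langle f,u\rangle=\langle y,f\rangle+z_\varepsilon\langle y,u\rangle+\langle\vartheta,u\rangle+\mu_j^{-1}\langle r-\alpha\mathcal Ww,u\rangle .$$

We have $|\mu_j|^{-1}\le\ell_j^2g^{-1/2}$ and $\ell_j\le\varepsilon^\gamma$. So $\|y\|_2\to0$ in probability, by Lemma 8(a). Also $\|\mathcal W^{-1/2}f\|_2\le\varepsilon^{-\kappa}$. By (6.5) and Proposition 9(b), the last term tends to zero in probability. Thus
$$|\langle f,u\rangle|\le(\|\vartheta\|_2+o(1))\|u\|_2+o(1).$$
In (7.6) we may take $Z_*$, and then $M$, arbitrarily large. This proves (7.3).

**(a)** This follows from (7.3), because $\|u\|_2\le\|f\|_2/|\operatorname{Im}z|$.

**(b)** Write $H_\varepsilon=H^\perp-\lambda_\varepsilon t$, where $t=|\mathbb T|^{-1}\int\xi$ is Gaussian and independent of $H^\perp$. The function
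$$F(z)=\lambda_\varepsilon^{-1}\big(\langle1,(H^\perp-\lambda_\varepsilon z)^{-1}1\rangle-a_\varepsilon\big)$$
maps the upper half-plane to itself.

Suppose that $\mathbb P(|F(t)|\le D)\ge c>0$ along a sequence $\varepsilon\to0$. Condition on $H^\perp$. With probability bounded below, the set $\{x\in\mathbb R:|F(x)|\le D\}$ then has harmonic measure bounded below as seen from $t+i$. On that set, the positive harmonic function $\operatorname{Im}(-1/(F+i))$ is at least $1/(1+D^2)$. Hence $|F(t+i)|\le D'$ with probability bounded below, for a constant $D'$.

On this event, $u=(H_\varepsilon-i\lambda_\varepsilon)^{-1}1$ satisfies
$$\|u\|_2^2=\operatorname{Im}F(t+i)\le D',\qquad |\langle1,u\rangle-a_\varepsilon|\le D'\lambda_\varepsilon .$$
This contradicts (7.3). ∎

### Proof of Theorem 3

**(a)** Use the flow from the proof of Theorem 1(b). By the first inequality in (6.1), the probability that some cutoff differs from one is at most
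$$C\sum_j\ell_j^{-4}\exp\Big(-\frac{(1-11\delta)S^2}{2\hat g_j}\Big)\lesssim\varepsilon^{(1-11\delta)S^2/2\lambda^2-4}.$$
Since $\lambda^2<4\pi^2/3=S^2/8$, this tends to zero, provided $\delta$ was chosen small enough in terms of $\lambda$.

Suppose all cutoffs equal one. Let $\mathcal Q=(Q_0,\dots,Q_{J-1},G_{\ge J}^{1/2})$, so that $\mathcal Q\mathcal Q^*=G$. By the Birman–Schwinger principle, $H_\varepsilon-E$ and $1-\mathcal Q^*V\mathcal Q$ have the same number of negative eigenvalues. Eliminate the positive blocks $1-Q_j^*K_jQ_j$ one after another. This preserves that number and leaves $1-T_\varepsilon$.

By (7.2), if $ZE\notin\operatorname{spec}(1-\Delta)$, the number converges in probability to the number of eigenvalues of $1-\Delta$ below $ZE$. This proves (a).

**(b)** Fix a small $\tau>0$. Since (1.1) is sharp, there is $\varphi\in C_c^\infty(\mathbb R^4)$ with $\|\varphi\|_4=1$ and $\|\nabla\varphi\|_2^2\le S+\tau$. Put $\ell=R\varepsilon$ with $R$ large and fixed, and let $\varphi_x=\ell^{-1}\varphi((\cdot-x)/\ell)$.

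The variable $\lambda_\varepsilon\langle\xi_\varepsilon,\varphi_x^2\rangle$ is centred Gaussian with variance at least $(1-\tau)\lambda^2g$. It exceeds $S+3\tau$ with probability at least $\varepsilon^{S^2/2\lambda^2+O(\tau)}$. Since $(1+\nu_\varepsilon)\|\varphi_x\|_2^2=O(g)$, on this event
$$\langle\varphi_x,H_\varepsilon\varphi_x\rangle\le-\tau\le-c\varepsilon^{-2}\|\varphi_x\|_2^2 .$$

We can choose $\asymp\varepsilon^{-4}$ points $x$ for which the supports are disjoint and these events are independent. Recall that $S^2/2=16\pi^2/3$. For $\tau$ small enough, at least $\varepsilon^{-a}$ of the events occur with probability tending to one. The min–max principle completes the proof. ∎
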